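\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\calclayout

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{claim}{Claim}[theo]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Crystallographic groups in real rank 2}
\author{Claude}
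\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Auslander conjecture for crystallographic groups whose Zariski closure has semisimple real rank at most $2$. The conjecture follows for linear part in $\mathrm{U}(n,2)$, $\mathrm{Sp}(n,2)$ or $\mathrm{G}_2$, and for complex affine manifolds up to complex dimension $5$.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite dimensional real vector space. A group $\Gamma\le\Aff(V)$ is \emph{crystallographic} if it acts properly discontinuously on $V$ with compact quotient. Up to finite index these are the fundamental groups of compact complete flat affine manifolds. Bieberbach showed that $\Gamma$ is virtually abelian when it preserves a Euclidean metric. The Auslander conjecture, which goes back to \cite{Aus}, predicts that $\Gamma$ is always virtually solvable. Fried and Goldman proved it in dimension $3$, \cite{FG}, Tomanov up to dimension $5$, \cite{Tom2}, and Abels, Margulis and Soifer up to dimension $6$, \cite{AMS3}. Compactness is essential, since Margulis found proper affine actions of free groups on $\R^3$, \cite{Mar1}.

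In arbitrary dimension the known results restrict the linear part. Goldman and Kamishima treated $\mathrm{O}(n,1)$, \cite{GK}, and Grunewald and Margulis all reductive groups of real rank $1$, \cite{GM}. The latter result is the basis of Barucchieri's classification of flat Hermite-Lorentz manifolds, \cite{Bar}, where the linear part is in $\mathrm{U}(n,1)$. To state what is known we need a notation.

\begin{defi}
For $\Gamma\le\Aff(V)$ let $\fs(\Gamma)$ be the sum of the non compact simple ideals in a Levi subalgebra of the real Zariski closure of $\Gamma$.
\end{defi}

A discrete group $\Gamma$ is virtually solvable exactly when $\fs(\Gamma)=0$.

\begin{theo}[Soifer \cite{Soi}, Tomanov \cite{Tom1}, see also \cite{DP}]\label{rank1}
If $\Gamma$ is crystallographic and $\fs(\Gamma)$ has no simple ideal of real rank greater than $1$, then $\Gamma$ is virtually solvable.
\end{theo}

In real rank $2$ Abels, Margulis and Soifer settled the case of $\mathrm{O}(n,2)$, \cite{AMS2}. In \cite{AMS3} they single out two open cases in dimension $7$, where the linear part is Zariski dense in $\mathrm{SO}(4,3)$ or in the split group $\mathrm{G}_2$. Our main result settles real rank $2$ completely, and with it the second of these cases.

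\begin{theo}\label{main}
If $\Gamma$ is crystallographic and $\fs(\Gamma)$ has real rank at most $2$, then $\Gamma$ is virtually solvable.
\end{theo}

By Theorem \ref{rank1} only simple algebras of rank $2$ have to be excluded. We exclude many simple algebras of higher rank at the same time.

\begin{theo}\label{simple}
If $\Gamma$ is crystallographic and $\fs(\Gamma)$ is simple, then its restricted root system is $A_r$ with $r\ge3$, or $B_r$ or $D_r$ with $r\ge3$ odd, or $E_6$.
\end{theo}

\begin{rema}
We do not prove the full conjecture. In particular the case of $\mathrm{SO}(4,3)$, of type $B_3$, remains open.
\end{rema}

Our starting point is the method of \cite{GM}, which also appears in \cite{Bar}. There one trades $\Gamma$ for the unipotent radical of an algebraic hull, which is transitive on $V$. The rest of the hull is controlled by the way it normalises this radical, and the discrete group is recovered from lattices in unipotent groups. In \cite{Bar} this is done for a group already known to be solvable. We apply it to a hypothetical non solvable group.\\

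The plan is the following. In Section \ref{Unip} we divide $V$ by the hull of the solvable radical of $\Gamma$. This gives a homogeneous space $W$ of a unipotent group, of dimension smaller than that of the symmetric space of $\fs(\Gamma)$. Reductions of this kind appear in \cite{Tom2} and \cite{DP}, and we include a proof.\\

In Section \ref{NotProper} we give a criterion, Theorem \ref{crit}, which forbids proper actions on such a space. The role of the longest element of the Weyl group in it comes from the sign argument of Margulis, \cite{Mar1}, as developed in \cite{AMS1} and by Smilga, \cite{Smi1,Smi2}. These works use an additive invariant of affine maps. On $W$ the invariant takes values in a non commutative group, and we replace the sign argument by the iteration $x\mapsto xhx^{-1}$.\\

In Section \ref{General} we apply the criterion to all the root systems concerned except $A_2$ and $G_2$. In Section \ref{A2} we treat $A_2$ by a direct argument.\\

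In Section \ref{G2} we come to $G_2$. Here proper affine actions with Zariski dense linear part exist, \cite{Smi1}, so the criterion cannot apply. We prove instead the following statement, in which the affine structure plays no role.

\begin{theo}\label{codim}
A Zariski dense discrete subgroup of the split real group $\mathrm{G}_2$ is never the fundamental group of a closed aspherical manifold of dimension $7$.
\end{theo}

The proof uses property (T) to produce an end of finite volume, and then finds a lattice in a unipotent group inside this end. Property (T) was used to count ends of rank one manifolds by Corlette and Iozzi, \cite{CI}. For other bounds on the homological dimension of discrete subgroups see \cite{CMW}.\\

Finally in Section \ref{topology} we draw the consequences for flat pseudo-K\"ahler manifolds and for complex affine manifolds.

\section{Unipotent transitive groups attached to a crystallographic group}\label{Unip}

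We identify real linear algebraic groups with their groups of real points. Let $G$ be a Zariski connected one, with Levi decomposition $G=L\ltimes U$, where $L$ is reductive and $U$ is the unipotent radical. Let $\fs$ be the sum of the non compact simple ideals of the Lie algebra of $L$. Denote by $S$ the adjoint group of $\fs$, by $X$ its symmetric space and by $\pi:G\to S$ the projection.

\begin{defi}
A \emph{unipotent space} of $G$ is a quotient $W=U/U'$, where $U'$ is a closed connected subgroup normalised by $L$. The group $U$ acts on it by translations and $L$ by conjugation. We write $o$ for the base point and $\fw=\fu/\fu'$ for its tangent space, which is an $L$-module.
\end{defi}

As a variety $W$ is an affine space. If $G\le\Aff(V)$, then $L$ fixes a point $o$ by complete reducibility. The orbit $Go=Uo$ is closed and is a unipotent space.

\begin{defi}
A subgroup $\Gamma\le G$ is \emph{recurrent} on $W$ if, for some compact set $C\subseteq W$, the set $\{\pi(\gamma)\ |\ \gamma\in\Gamma,\ \gamma C\cap C\ne\emptyset\}$ is unbounded in $S$.
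\end{defi}

\begin{prop}\label{reduction}
Let $\Gamma$ be crystallographic. After passing to a subgroup of finite index, the Zariski closure $G$ of $\Gamma$ is connected and has a unipotent space $W$ such that
\begin{enumerate}
\item $\Lambda=\pi(\Gamma)$ is discrete, torsion free and Zariski dense in $S$,
\item $\Gamma$ acts on $W$ through $\Lambda$, and $\Lambda$ acts properly and cocompactly, so that $\Gamma$ is not recurrent on $W$,
\item if $\fs$ is simple of real rank at least $2$, then $\dim W<\dim X$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $G$ is connected and, by Selberg's lemma, that $\Gamma$ is torsion free. Its cohomological dimension is $\dim V$, and it acts properly on the contractible manifold $Uo$. Hence $V=Uo=U/U_o$, and every point of $V$ is fixed by a conjugate of $L$.

Let $R$ be the solvable radical of $G$. By a theorem of Auslander, \cite[Theorem 8.24]{Rag}, the closure of the image of $\Gamma$ in $G/R$ has solvable identity component. This component is normalised by a Zariski dense subgroup of a semisimple group, so it is trivial. Thus the image is discrete, and we may assume that it is torsion free. Since $G/R\to S$ has compact kernel we get (1), and $\Lambda\cong\Gamma/\Delta$ with $\Delta=\Gamma\cap R$.

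Let $D$ be the Zariski closure of $\Delta$ and $U_D=D\cap U$. Both are normal in $G$. As $R/U$ is a central torus of $G/U$, the group $D/U_D$ is diagonalisable and central in $G/U_D$. So it lies in every Levi subgroup of $G/U_D$. Hence $D=(D\cap L')U_D$ for every conjugate $L'$ of $L$, and $D$ and $U_D$ have the same orbits in $V$.

\begin{claim}
There is a compact set $C_0\subseteq U_D$ such that $Dy=\Delta C_0y$ for all $y\in V$.
\end{claim}
\begin{proof}
A Zariski dense subgroup of a unipotent group is cocompact. This applies to $[\Delta,\Delta]$ in $D'=[D,D]\le U_D$, so $D'=[\Delta,\Delta]C_1$ with $C_1$ compact. The commutative group $D/D'$ is the product of its semisimple part and of $U_D/D'$. The projection $D\to U_D/D'$ has kernel $D'(D\cap L')$, for every $L'$, and maps $\Delta$ to a Zariski dense subgroup. So there is a compact set $C_2\subseteq U_D$, independent of $L'$, with
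\[D=\Delta D'C_2(D\cap L')=\Delta C_1C_2(D\cap L').\]
It remains to choose $L'$ fixing $y$.
\end{proof}

Put $W=U_D\backslash V=U/U_DU_o$. The group $D$ acts trivially on it, so $\Lambda$ acts, and the action is cocompact. A compact set $C\subseteq W$ is the image of a compact set $C'\subseteq V$. If $\gamma C$ meets $C$ then $\gamma C'$ meets $\Delta C_0C'$, so $\gamma$ lies in finitely many cosets of $\Delta$. This proves (2).

Now $\Lambda\backslash W$ is a closed manifold homotopy equivalent to $\Lambda\backslash X$. Hence $\dim W\le\dim X$, and equality forces $\Lambda$ to be a cocompact lattice. By Margulis superrigidity, \cite[Chapter IX, \S6]{Mar2}, every real linear representation of a lattice in a simple group of rank at least $2$ has semisimple Zariski closure. In case of equality $G/D$ would thus be semisimple. Then $U_D=U$ and $W$ would be a point, which is absurd.
\end{proof}

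\section{Groups of motions that are not properly discontinuous}\label{NotProper}

Assume $\fs\ne0$. Let $\fa$ be a maximal split abelian subspace of $\fs$ and $A=\exp\fa\le L$. Let $w$ be an element of the connected subgroup of $L$ with Lie algebra $\fs$ that normalises $\fa$ and induces the longest element of the Weyl group. Put
\[\fa_0=\{a\in\fa\ |\ \Ad(w)a=-a\}.\]

\begin{theo}\label{crit}
Let $W$ be a unipotent space of $G$. Suppose that, for some choice of $w$, every vector of $\fw$ killed by $\fa_0$ is killed by $\fa$ and fixed by $w$. Then every Zariski dense subgroup $\Gamma\le G$ is recurrent on $W$.
\end{theo}

The hypothesis passes to submodules. So we may replace $\Gamma$, $G$ and $W$ by $[\Gamma,\Gamma]$, $[G,G]$ and $[G,G]o$, and we assume in this section that $L$ is semisimple. Notice also that recurrence is not affected by conjugating $\Gamma$ in $G$.

\subsection{Three open cells}

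The hyperbolic part in the Jordan decomposition of an element of $G$ is conjugate to $\exp a$ for a unique $a$ in the closed Weyl chamber. By a theorem of Benoist, \cite{Ben}, the closure of the union of the rays $\R_+a$ coming from $\Gamma$ is a convex cone with non empty interior, invariant under $-\Ad(w)$. Its interior therefore meets $\fa_0$. Choose a point $a_0$ of this intersection at which the only weights of $\fg$ that vanish are those that vanish on $\fa_0$.

Let $\fg^+$ and $\fg^-$ be the sums of the negative and of the positive eigenspaces of $\ad a_0$ respectively, and let $G^\pm$ be the corresponding unipotent groups. The centraliser of $a_0$ in $G$ is $Z=MA\ltimes U_0$, where $M\le L$ is compact and $U_0\le U$. The element $w$ normalises $Z$, exchanges $G^+$ and $G^-$, and satisfies $w^2\in Z$.

Take $g\in\Gamma$ whose ray is close to that of $a_0$ and lies in the kernel of no non zero weight of $\fg$. After conjugating $\Gamma$, the hyperbolic part of $g$ is in $A$ and $g$ centralises $A$. Then $g\in Z$ and
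\begin{equation}\label{contract}
\Ad(g)^k\to0\text{ on }\fg^+,\qquad \Ad(g)^{-k}\to0\text{ on }\fg^-\qquad(k\to+\infty).
\end{equation}

The three sets
\[\Omega=G^+ZG^-,\qquad\Omega^+=G^+(Zw)G^+=\Omega w,\qquad\Omega^-=G^-(Zw)G^-\]
are Zariski open in $G$. In each of them the three factors of an element $x$ are unique and are regular functions of $x$. We write $[x]$ for the middle one.

The group $Z\cup Zw$ preserves $N=U_0o$, an affine space whose tangent space at $o$ is the part of $\fw$ killed by $\fa_0$. By hypothesis $A$ and $w$ act trivially on this tangent space. The group they generate acts completely reducibly on $\fu_0$, so it fixes pointwise a complement $\mathfrak{m}$ of $\fu_0\cap\fu'$ in $\fu_0$. Since $\exp(\mathfrak{m})o$ is a neighbourhood of $o$ in $N$, both $A$ and $w$ act trivially on $N$.

Let $\rho$ be the representation of $Z\cup Zw$ on a finite dimensional invariant space $\mathcal{E}$ of polynomial functions on $N$ that contains a system of coordinates. Then $\rho(A)=\rho(w)=1$. Choose an $M$-invariant inner product and an $M$-invariant orthogonal decomposition $\mathcal{E}=\bigoplus\mathcal{E}_i$ in which $\rho(U_0)$ is block upper triangular with identity blocks on the diagonal. Every $\rho(z)$ is then block upper triangular. Its diagonal part $m(z)$ defines a homomorphism $m$ onto the compact group $\rho(M)$.

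\begin{lemm}\label{dense}
For each sign, the elements $m([h])$ with $h\in\Gamma\cap\Omega^\pm$ are dense in $\rho(M)$.
\end{lemm}
\begin{proof}
Let $E$ and $E^+$ be the closures of the sets of $m([h])$ for $h\in\Gamma\cap\Omega$ and for $h\in\Gamma\cap\Omega^+$. Both are non empty. Let $h=h_+[h]h_-$ be in $\Gamma\cap\Omega$, and let $h'$ be in $\Gamma\cap\Omega$ or in $\Gamma\cap\Omega^+$, with first factor $h'_+$. By (\ref{contract}) we have $(g^{-k}h_-g^k)h'_+\to h'_+$. So for large $k$ this element lies in $\Omega$, and its middle factor $z_k$ tends to $1$. It follows that $hg^kh'$ lies in the same cell as $h'$ and that
\[[hg^kh']=[h]\,g^kz_k\,[h'].\]
Along a subsequence $m(g)^k\to1$. Hence $EE\subseteq E$ and $EE^+\subseteq E^+$.

A closed subsemigroup of a compact group is a subgroup, and a compact linear group is the set of real points of its Zariski closure. As $\Gamma\cap\Omega$ is Zariski dense in $\Omega$, the Zariski closure of $E$ contains $\rho(M)$. Therefore $E=\rho(M)$, and then $E^+=\rho(M)$. For $\Omega^-$ replace $g$ and $a_0$ by $g^{-1}$ and $-a_0$.
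\end{proof}

\subsection{The iteration}

Fix an inner product on $\fg$. For $v\in G^+$ let $|v|$ be its distance from $1$ in the associated left invariant metric of $G^+$. Then $|vv'|\le|v|+|v'|$, $|v^{-1}|=|v|$ and $|\exp x|\le\|x\|$. For $b\in Zw$ let $\varepsilon(b)$ be the larger of the norms of the two maps $\Ad(b^{\pm1}):\fg^-\to\fg^+$.

\begin{proof}[Proof of Theorem \ref{crit}]
By Lemma \ref{dense} there are $h\in\Gamma\cap\Omega^-$ and $h'\in\Gamma\cap\Omega^+$ with $m([h])$ and $m([h'])$ at distance less than $1/8$ from $1$ in operator norm. Choose $r>0$ such that, for $v\in G^+$ with $|v|\le r$,
\begin{equation}\label{junction}
vhv^{-1}=z\,c\,z',\qquad z,z'\in G^-,\quad c\in Zw,\quad\|m(c)-1\|\le1/8.
\end{equation}
These $z,c,z'$ range over compact sets. Let $\kappa$ bound $\|\log z\|$, $\|\log z'\|$ and $\|\Ad(c^{\pm1})\|$.

Put $x_0=g^kh'g^{-k}=u_0b_0v_0$, with $u_0,v_0\in G^+$ and $b_0=g^k[h']g^{-k}$. Then $\|m(b_0)-1\|<1/8$. By (\ref{contract}) we can fix $k$ so large that
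\[|u_0|,|v_0|\le r/2,\qquad \kappa\,\varepsilon(b_0)\le\min(1/2,r/4).\]
Define elements of $\Gamma$ by $x_{n+1}=x_nhx_n^{-1}$.

\begin{claim}
We have $x_n=u_nb_nv_n$ with $u_n,v_n\in G^+$, $b_n\in Zw$ and
\[\varepsilon(b_n)\le2^{-n}\varepsilon(b_0),\qquad|u_n|,|v_n|\le r/2+(2-2^{1-n})\kappa\,\varepsilon(b_0)\le r.\]
Moreover $b_{n+1}=b_nc_nb_n^{-1}$, where $c_n$ is one of the elements $c$ of (\ref{junction}).
\end{claim}
\begin{proof}
Assume the first assertion for $n$ and write $v_nhv_n^{-1}=zc_nz'$ as in (\ref{junction}). Then
\[x_{n+1}=\big(u_n\,b_nzb_n^{-1}\big)\big(b_nc_nb_n^{-1}\big)\big(b_nz'b_n^{-1}\,u_n^{-1}\big).\]
The elements $b_nzb_n^{-1}$ and $b_nz'b_n^{-1}$ lie in $G^+$, at distance at most $\kappa\,\varepsilon(b_n)$ from $1$. This gives the bound on $u_{n+1}$ and $v_{n+1}$. Since $c_n^{\pm1}$ maps $\fg^+$ to $\fg^-$, we also have $\varepsilon(b_{n+1})\le\kappa\,\varepsilon(b_n)^2\le\varepsilon(b_n)/2$.
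\end{proof}

\begin{claim}
The points $b_no$ stay in a compact set.
\end{claim}
\begin{proof}
Rescale the inner products of the spaces $\mathcal{E}_i$ by successive powers of a large number, so that the blocks above the diagonal shrink. The norms of block diagonal operators do not change. As the $c$ of (\ref{junction}) range over a compact set, we obtain an operator norm $\|\cdot\|'$ with $\|\rho(c)-1\|'\le1/6$ for all of them and $\|\rho(b_0)-1\|'\le1/2$. If $\|\rho(b_n)-1\|'\le1/2$, then
\[\|\rho(b_{n+1})-1\|'\le\|\rho(b_n)\|'\,\|\rho(c_n)-1\|'\,\|\rho(b_n)^{-1}\|'\le\tfrac32\cdot\tfrac16\cdot2=\tfrac12.\]
So the operators $\rho(b_n)^{\pm1}$ are bounded, and so are the coordinates of $b_no$.
\end{proof}

The element $x_n$ sends $v_n^{-1}o$ to $u_nb_no$, and both sequences are bounded. On the other hand $\varepsilon(b_n)\to0$, so $\pi(b_n)$ contracts $\fs\cap\fg^-\ne0$ more and more. Hence $\pi(b_n)$ is unbounded, and so is $\pi(x_n)$.
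\end{proof}

\begin{rema}\label{trivial}
The hypothesis of Theorem \ref{crit} holds when $\fs$ acts trivially on $\fw$.
\end{rema}

\section{Simple Levi factors, the general case}\label{General}

We now show that the bound of Proposition \ref{reduction} usually implies the hypothesis of Theorem \ref{crit}. For restricted root systems and their multiplicities we refer to \cite[Appendix C]{Kna}. A root is called long if it has maximal length.

\begin{prop}\label{general}
Let $\fs$ be simple of rank $r\ge2$, with restricted root system $C_r$, $BC_r$, $F_4$, $E_7$, $E_8$, or else $B_r$ or $D_r$ with $r$ even. If $\dim W<\dim X$, every Zariski dense subgroup of $G$ is recurrent on $W$.
\end{prop}
\begin{proof}
We first bound the weights of $\fw$.

\begin{claim}
If $\beta$ is a long restricted root, the eigenvalues of its coroot $\beta^\vee$ on $\fw$ lie in $\{-1,0,1\}$.
\end{claim}
\begin{proof}
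We may take for $\beta$ the highest restricted root. Let $E$ be a non trivial irreducible constituent of $\fw\otimes\C$, so that $\dim E<\dim X$.

Suppose that $\fs$ is a complex Lie algebra. Then $\dim X=\dim_\C\fs$ and $E=E_1\otimes\overline{E_2}$ with $E_1,E_2$ irreducible complex modules. If both were non trivial, $\fs$ would embed in each $\mathfrak{sl}(E_i)$ and we would have $\dim E>\dim_\C\fs$. So one of them is trivial and the other appears in Appendix \ref{table}. As $\fs$ is not of type $A$, the claim follows.

Suppose that $\fs=\mathfrak{sp}(p,q)$ and let $n=p+q\ge4$. Then $\dim X=4pq\le n^2<2n^2-n-1$, so $E$ is the standard module by Appendix \ref{table}. Its restricted weights are among $0,\pm e_i$, and $\beta=2e_1$.

In all other cases $\fs\otimes\C$ is simple and $\beta$ has multiplicity $1$. The highest root $\theta$ of $\fs\otimes\C$ and its complex conjugate both restrict to $\beta$. So they are equal, and $\beta^\vee=\theta^\vee$. By Appendix \ref{table} the claim can only fail for the symmetric square in type $A$, that is for $\fs=\mathfrak{su}(p,q)$. With $n=p+q$ this module has dimension $n(n+1)/2>2pq=\dim X$, so it does not occur.
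\end{proof}

In each of our root systems $-1$ is the product of the reflections in $r$ pairwise orthogonal long roots $\beta_i$. One takes the $2e_i$ in types $C_r$ and $BC_r$, the $e_{2i-1}\pm e_{2i}$ in types $B_r$, $D_r$ and $F_4$, and any $r$ orthogonal roots in types $E_7$ and $E_8$. Let $w_i$ represent the reflection in $\beta_i$ inside a subgroup locally isomorphic to $\mathrm{SL}(2,\R)$ attached to $\beta_i$. Then $w=w_1\cdots w_r$ induces $-1$, so $\fa_0=\fa$. By the claim each of these subgroups acts on $\fw$ by trivial and two dimensional modules only. It therefore fixes every vector killed by $\fa$. Hence $w$ fixes these vectors, and Theorem \ref{crit} applies.
\end{proof}

\section{Simple Levi factors, the type \texorpdfstring{$A_2$}{A2}}\label{A2}

Here the middle weight of the standard module vanishes on $\fa_0$ but not on $\fa$, so Theorem \ref{crit} does not apply to this module. It is small enough to be handled by hand.

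\begin{prop}\label{typeA}
Let $\fs$ be simple with restricted root system $A_2$. If $\dim W<\dim X$, every Zariski dense subgroup $\Gamma\le G$ is recurrent on $W$.
\end{prop}
\begin{proof}
Replacing $\Gamma$ and $G$ by terms of their derived series, and $W$ by the orbit of $o$, we may assume that $G$ is perfect. By Remark \ref{trivial} we may also assume that $\fs$ acts non trivially on $\fw$. This excludes $\mathfrak{e}_{6(-26)}$, for which $\dim X=26$ while non trivial modules have dimension at least $27$. So $\fs=\mathfrak{sl}(3,\F)$ with $\F=\R,\C$ or $\mathbb{H}$, and $\dim X=5,8$ or $14$. The smallest non trivial real modules have dimension $3,6$ or $12$, and the next ones $6,9$ or $15$. Hence, up to an automorphism of $\fs$, we have $\fw=\F^3$ or $\fw=\F^3\oplus\R$.

Let $\fu''=\fu'+[\fu,\fu]$. Since $\fu$ is nilpotent, $\fu/\fu''$ is a non zero quotient of $\fw$. The semisimple group $L$ acts trivially on the summand $\R$, which cannot survive in $\fu/\fu''$ because $G$ is perfect. So $\fu/\fu''=\F^3$. The subalgebra $\fu'$ has codimension at most $1$ in $\fu''$, hence it is an ideal of $\fu''$. The group $T=U''/U'$, which is trivial or isomorphic to $\R$, acts on $W$ on the right. This action commutes with $G$, and the quotient is the affine space $U/U''=\F^3$.

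By Benoist's theorem we can find, after conjugating $\Gamma$, an element $g\in\Gamma$ whose hyperbolic part is $\exp a$, where $a\in\fa$ lies in the kernel of no non zero weight of $\fg$. The three weights of $\F^3$ sum to zero. Replacing $g$ by $g^{-1}$ if necessary, we may assume that two of them are negative on $a$. Let $\Pi\subseteq\F^3$ be the sum of the two weight spaces.

The element $g$ centralises $A$, and the centraliser of $A$ in $U$ lies in $U''$. So $g$ fixes the origin of $\F^3$, and $go=o\tau$ for some $\tau\in T$. A point $z\in W$ above $\Pi$ can be written $z=uo\sigma$, where $\sigma\in T$ and where $u\in U$ satisfies $g^kug^{-k}\to1$. Therefore
\begin{equation}\label{converge}
g^kz\,\tau^{-k}=(g^kug^{-k})\,o\sigma\longrightarrow o\sigma.
\end{equation}

By Zariski density there is $h\in\Gamma$ with the following two properties. The affine subspaces $\Pi$ and $h^{-1}\Pi$ are transverse, so that they meet. And $\pi(h)$ lies outside the proper parabolic subgroup of those $s\in S$ for which $\pi(g)^ks\,\pi(g)^{-k}$, $k\ge0$, is bounded. Choose $z\in W$ above $\Pi\cap h^{-1}\Pi$. The element $g^khg^{-k}$ sends $g^kz\,\tau^{-k}$ to $g^k(hz)\tau^{-k}$. Both sequences converge by (\ref{converge}), while $\pi(g^khg^{-k})$ is unbounded.
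\end{proof}

\section{Lattices in unipotent groups and the type \texorpdfstring{$G_2$}{G2}}\label{G2}

In this section $S$ is the split real group $\mathrm{G}_2$ and $X=S/K$, of dimension $8$. We fix a $K$-invariant Euclidean norm on $\fs$. Homology and cohomology have coefficients in $\mathbb{Z}/2$. We need two classical facts about small elements and one arithmeticity theorem.

\begin{lemm}[Zassenhaus, Kazhdan and Margulis, {\cite{KM}, \cite[Chapters VIII and XI]{Rag}}]\label{KM}
There are $\varepsilon_0>0$ and a compact set $\mathcal{C}\subseteq S$ with the following properties.
\begin{enumerate}
\item For every discrete subgroup $\Lambda\le S$, the $x\in\fs$ with $\|x\|<\varepsilon_0$ and $\exp x\in\Lambda$ generate a nilpotent subalgebra.
\item For every nilpotent subalgebra $\fn\subseteq\fs$ there is $c\in\mathcal{C}$ with $\|\Ad(c)^{-1}x\|\ge2\|x\|$ for all $x\in\fn$.
\end{enumerate}
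\end{lemm}

\begin{theo}[Oh \cite{Oh}, Benoist and Miquel \cite{BM}]\label{BM}
A Zariski dense discrete subgroup of a simple real algebraic group of real rank at least $2$ that contains a lattice of the unipotent radical of a proper parabolic subgroup is a non cocompact arithmetic lattice.
\end{theo}

The next lemma explains how such a lattice will appear.

\begin{lemm}\label{Borel}
Let $B$ be a Borel subgroup of $S$. A discrete torsion free subgroup of $B$ of cohomological dimension at least $6$ contains a lattice of the unipotent radical of a proper parabolic subgroup of $S$.
\end{lemm}
\begin{proof}
Write $\fa\oplus\fn$ for the Lie algebra of $B$, so that $\dim\fa=2$ and $\dim\fn=6$. Up to finite index our group lies in the identity component of $B$, which is simply connected and split solvable. By a theorem of Saito, \cite{Sai}, it is then a cocompact lattice in a closed connected subgroup $F$. This group is unimodular and $\dim F\ge6$. Let $\mathfrak{f}$ be its Lie algebra, let $\fn_0=\mathfrak{f}\cap\fn$, and let $\fa_1$ be the projection of $\mathfrak{f}$ to $\fa$.

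As $\fn_0\ne0$ and $F$ is unimodular, $\fa_1$ contains no element on which all the positive roots are positive. So $\dim\fa_1\le1$. If $\fa_1=0$ then $\mathfrak{f}=\fn$ and we are done. Otherwise $\fa_1=\R a$ and $\dim\fn_0\ge5$, so that $\fn_0$ contains $[\fn,\fn]$. Let $\alpha,\beta$ be the simple roots. We have $\alpha(a)\ne\beta(a)$, since otherwise all the positive roots would have the same strict sign on $a$. The subspace $\fn_0/[\fn,\fn]$ of $\fs_\alpha\oplus\fs_\beta$ is non zero and $a$-invariant, so it is a sum of root spaces. Hence $\fn_0$ is the nilradical of a proper parabolic subalgebra.

The roots of $\fn_0$ span $\fa^*$, so $\fn_0$ is also the nilradical of $\mathfrak{f}$. A lattice in a connected solvable Lie group meets the nilradical in a lattice, \cite[Theorem 3.3]{Rag}, and the lemma follows.
\end{proof}

\begin{theo}[Theorem \ref{codim}]
A Zariski dense discrete subgroup $\Lambda\le S$ is not the fundamental group of a closed aspherical $7$-manifold.
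\end{theo}
\begin{proof}
Suppose that it is. Then $\Lambda$ is torsion free and $Y=\Lambda\backslash X$ is an $8$-manifold with $H^1_c(Y)\cong H_7(Y)=\mathbb{Z}/2$.

\begin{claim}
After passing to a subgroup of index at most $2$, there are a compact set $Y_0\subseteq Y$ and a partition $Y\setminus Y_0=E_1\sqcup E_2$ into open sets with the following property. If $Y_1$ is a compact submanifold of dimension $8$ containing $Y_0$ in its interior, each hypersurface $\partial Y_1\cap E_i$ represents the generator of $H_7(Y)$.
\end{claim}
\begin{proof}
The generator of $H^1_c(Y)$ has an image in $H^1(Y)=\mathrm{Hom}(\Lambda,\mathbb{Z}/2)$, and we pass to the kernel of this image. Pulling back $H^1_c$ is Poincar\'e dual to the transfer on $H_7$, which sends fundamental class to fundamental class. So the generator of $H^1_c(Y)$ now maps to $0$ in $H^1(Y)$. It is therefore the coboundary of a locally constant function $Y\setminus Y_0\to\mathbb{Z}/2$, for some compact set $Y_0$. Let $E_1,E_2$ be the two level sets. The Poincar\'e dual of this coboundary is the class of $\partial Y_1\cap E_i$.
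\end{proof}

\begin{claim}
One of $E_1,E_2$ has finite volume.
\end{claim}
\begin{proof}
Let $f$ be a continuous function on $Y$ that equals $1$ on $E_1$ and $0$ on $E_2$ outside a compact set, and lift it to $\Lambda\backslash S$. For $s\in S$ the function $s\cdot f-f$ has compact support. So $s\mapsto s\cdot f-f$ is a continuous cocycle with values in $L^2(\Lambda\backslash S)$. The group $S$ has property (T), so this cocycle is a coboundary, \cite[Theorems 1.6.1 and 2.12.4]{BHV}. Thus $f$ differs from an $S$-invariant function, that is from a constant, by an element of $L^2$. The constant cannot be both $0$ and $1$.
\end{proof}

Call this set $E$. For a non trivial unipotent element $u\in\Lambda$ define an open subset of $X$ by
\[B_u=\{sK\ |\ \|\Ad(s)^{-1}\log u\|<\varepsilon_0\}.\]

\begin{claim}
Outside a compact subset of $Y$, the set $E$ is covered by the images of the $B_u$.
\end{claim}
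\begin{proof}
We follow the argument of \cite{KM}. For $s\in S$ let
\[\mathcal{L}(s)=\{x\in\fs\setminus\{0\}\ |\ s\exp(x)s^{-1}\in\Lambda\},\]
and let $r(s)$ be the infimum of the norms of its elements. Then $r$ is a function on $Y$, bounded away from $0$ on compact sets. For every $\varepsilon>0$ the set $E\cap\{r\ge\varepsilon\}$ is relatively compact, since otherwise $E$ would contain infinitely many disjoint embedded balls of the same radius.

Let $\delta$ bound the distance from $K$ to $cK$, and let $\kappa\ge1$ bound $\|\Ad(c)\|$, for $c\in\mathcal{C}$. Choose $\varepsilon_1\le\varepsilon_0/\kappa$ smaller than the values of $r$ on the closed $\delta$-neighbourhood of $Y_0$. Suppose that $s$ lies above $E$ and that $r(s)<\varepsilon_1$. By Lemma \ref{KM} the elements of $\mathcal{L}(s)$ of norm less than $\varepsilon_0$ generate a nilpotent subalgebra, which is expanded by some $c\in\mathcal{C}$. The point $sc$ still lies above $E$, and $\mathcal{L}(sc)=\Ad(c)^{-1}\mathcal{L}(s)$. Every element of $\mathcal{L}(sc)$ of norm less than $\varepsilon_1$ comes from an element of $\mathcal{L}(s)$ of norm less than $\varepsilon_0$, hence from one of at most half its norm. In particular $r(sc)\ge\min(\varepsilon_1,2r(s))$.

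Repeating this step gives $s=s_0,s_1,\ldots,s_n$, where $n$ is the first index with $r(s_n)\ge\varepsilon_1$. The point $s_{n-1}$ lies above a fixed compact subset of $Y$, and $n\to\infty$ as $s$ goes to infinity in $E$. Take $x'\in\mathcal{L}(s_{n-1})$ with $\|x'\|<\varepsilon_1$. It is conjugate to some $x\in\mathcal{L}(s)$ with $\|x\|\le2^{1-n}\varepsilon_1$. By discreteness $\exp x'$ is conjugate to an element of a fixed finite subset of $\Lambda$. So the eigenvalues of $\Ad(\exp x)$ lie in a fixed finite set, and for large $n$ they all equal $1$. Since $x$ is small it is then nilpotent, and $sK\in B_u$ for $u=s\exp(x)s^{-1}$.
\end{proof}

\begin{claim}
There is a Borel subgroup $B\le S$ with $H_6(\Lambda\cap B)\ne0$.
\end{claim}
\begin{proof}
Let $\mathcal{T}$ be the Tits building of $S$. It is the graph whose vertices are the maximal parabolic subgroups and whose edges are the Borel subgroups.

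The fixed set in $\mathcal{T}$ of a non trivial unipotent subgroup is a tree. Indeed this subgroup lies in the unipotent radical of a Borel subgroup, so it fixes an edge, with midpoint $p$. It fixes no opposite edge, because the unipotent radical acts freely on these. Every point of $\mathcal{T}$ other than the midpoints of the opposite edges is joined to $p$ by a unique shortest path. So the fixed set contracts to $p$ along these paths.

By the first and third claims there is a closed hypersurface $\Sigma\subseteq E$ that represents the generator of $H_7(Y)$ and whose preimage $\widetilde\Sigma\subseteq X$ is covered by the $B_u$. Triangulate $\Sigma$ so finely that each simplex $\sigma$ of $\widetilde\Sigma$ lies in some $B_u$. By Lemma \ref{KM} the elements $\log u$ with $\sigma\subseteq B_u$ generate a nilpotent subalgebra. As they are nilpotent elements, Lie's theorem shows that these $u$ generate a unipotent subgroup. Let $\mathcal{T}_\sigma$ be the tree that it fixes. We have $\mathcal{T}_{\sigma'}\subseteq\mathcal{T}_\sigma$ when $\sigma'$ is a face of $\sigma$, and $\mathcal{T}_{\lambda\sigma}=\lambda\mathcal{T}_\sigma$ for $\lambda\in\Lambda$. Since $\Lambda$ acts freely on the simplices, induction over the skeleta gives an equivariant map $\widetilde\Sigma\to\mathcal{T}$ sending each $\sigma$ into $\mathcal{T}_\sigma$.

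The non zero map $H_7(\Sigma)\to H_7(\Lambda)$ therefore factors through the equivariant homology group $H_7^\Lambda(\mathcal{T})$. For an action on a graph without inversions there is an exact sequence
\[\bigoplus_vH_7(\Lambda_v)\longrightarrow H^\Lambda_7(\mathcal{T})\longrightarrow\bigoplus_eH_6(\Lambda_e),\]
where $v$ and $e$ run over representatives of the orbits of vertices and of edges. By Zariski density $\Lambda_v$ has infinite index in $\Lambda$. So it is the fundamental group of a non compact aspherical $7$-manifold, and $H_7(\Lambda_v)=0$. Hence $H_6(\Lambda_e)\ne0$ for some edge $e$.
\end{proof}

By Lemma \ref{Borel} and Theorem \ref{BM} the group $\Lambda$ is a non cocompact arithmetic lattice. By Borel and Serre, \cite{BS}, such a group is a duality group whose dualising module has infinite rank. It is thus not the fundamental group of a closed aspherical manifold, a contradiction.
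\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorems \ref{simple} and \ref{main}]
Let $\Gamma$ be crystallographic with $\fs=\fs(\Gamma)$ simple. By Theorem \ref{rank1} its rank is at least $2$. Proposition \ref{reduction} gives a unipotent space $W$, with $\dim W<\dim X$, on which $\Gamma$ is not recurrent. Propositions \ref{general} and \ref{typeA} exclude all the root systems not listed in Theorem \ref{simple}, except $G_2$.

Suppose that the root system is $G_2$. By Remark \ref{trivial} the module $\fw$ is non trivial. If $\fs$ is complex, this gives $\dim W\ge14=\dim X$, which is impossible. If $\fs$ is split, it gives $7\le\dim W<8$. Then $\Lambda\backslash W$ is a closed aspherical $7$-manifold, against Theorem \ref{codim}. This proves Theorem \ref{simple}.

If $\fs(\Gamma)$ has rank at most $2$, either Theorem \ref{rank1} applies or $\fs(\Gamma)$ is simple of rank $2$. The second case has just been excluded, so Theorem \ref{main} follows.
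\end{proof}

\section{Topological considerations}\label{topology}

Let $\Gamma\backslash V$ be a compact complete flat affine manifold. If $\Gamma$ is virtually solvable, then by \cite[Corollary 1.5]{FG} the manifold is finitely covered by the quotient of a simply transitive solvable group by a lattice. We say in this case that it is \emph{virtually a solvmanifold}.

\begin{coro}\label{holonomy}
A compact complete flat affine manifold whose linear holonomy lies in a reductive algebraic group of real rank at most $2$ is virtually a solvmanifold. This applies to flat pseudo-K\"ahler manifolds of complex signature $(n,2)$, to flat pseudo-hyperk\"ahler manifolds of quaternionic signature $(n,2)$, and to flat manifolds with holonomy in the split or the complex group $\mathrm{G}_2$.
\end{coro}
\begin{proof}
A Levi subgroup of the Zariski closure of $\Gamma$ fixes a point, so it embeds in the given group. Hence Theorem \ref{main} applies. The groups $\mathrm{U}(n,2)$, $\mathrm{Sp}(n,2)$ and $\mathrm{G}_2$ have real rank at most $2$.
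\end{proof}

For complex affine manifolds the theorem of \cite{AMS3} reaches complex dimension $3$. We can go two steps further.

\begin{coro}
A compact complete complex affine manifold of complex dimension $n\le5$ is virtually a solvmanifold.
\end{coro}
\begin{proof}
We may assume that the Zariski closure $G$ of $\Gamma$ is connected. As $\Gamma$ acts freely, the linear part of each of its elements has the eigenvalue $1$. By Zariski density the same holds in $G$, so $0$ is a weight of $\fa$ on $\C^n$. There are thus at most four non zero weights, counted with complex multiplicity. They span $\fa^*$ and their sum is zero, so $\dim\fa\le3$. By Theorem \ref{main} we may assume $\dim\fa=3$.

Then there are four non zero weights $\lambda_1,\ldots,\lambda_4$, and their only relation is $\sum\lambda_i=0$. The Weyl group permutes them, and its reflections are transpositions. It fixes no non zero vector, so it is the whole symmetric group and the roots are multiples of the $\lambda_i-\lambda_j$. With a suitable numbering $\fa_0$ is given by $\lambda_1+\lambda_4=\lambda_2+\lambda_3=0$, and no $\lambda_i$ vanishes on it. So a vector killed by $\fa_0$ has weight zero. Since no root is a weight, this vector is killed by all the root spaces, hence by $\fs$. By Theorem \ref{crit} the group $\Gamma$ is recurrent on the closed orbit $Go\subseteq\C^n$, which contradicts properness.
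\end{proof}

\begin{rema}
By Corollary \ref{holonomy}, the classification up to finite cover of flat compact complete pseudo-K\"ahler manifolds of signature $(n,2)$ reduces to that of lattices in simply transitive groups. This is the problem studied in \cite{Bar} for signature $(n,1)$.
\end{rema}

\appendix
\section{}\label{table}

We list the non trivial irreducible modules of a complex simple Lie algebra $\fg$ whose dimension is less than $\dim\fg$, up to automorphisms of $\fg$. The list is classical, see \cite{AVE}.
\begin{itemize}
\item $\mathfrak{sl}(n,\C)$: the standard module, its exterior square, its symmetric square for $n\ge3$, and its third exterior power for $n=6,7,8$.
\item $\mathfrak{so}(n,\C)$ with $n\ge7$: the standard module, and the spin or half spin modules for $n\le14$.
\item $\mathfrak{sp}(2n,\C)$ with $n\ge2$: the standard module, the second fundamental module, of dimension $2n^2-n-1$, and the third fundamental module for $n=3$.
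\item $\mathfrak{g}_2$, $\mathfrak{f}_4$, $\mathfrak{e}_6$, $\mathfrak{e}_7$: the modules of dimension $7$, $26$, $27$, $56$ respectively.
\item $\mathfrak{e}_8$: none.
\end{itemize}
Let $\theta$ be the highest root. Except for the symmetric square, the highest weight of each of these modules takes the value $1$ on $\theta^\vee$. The eigenvalues of $\theta^\vee$ then lie in $\{-1,0,1\}$.

\end{document}
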